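\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\edim}{edim}

\title{Albanese towers and the ergodic dimension of lattices in $\text{PU}(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every lattice in $\PU(n,1)$ has ergodic dimension $n$ in the sense of Gaboriau. This is half the real dimension of the ball, and the best upper bound known to us before was $2n-1$. As a consequence, the $L^2$ Betti numbers of every discrete subgroup of $\PU(n,1)$ vanish in all degrees above $n$. The proof uses the tower of abelian covers defined by the Albanese map, and it applies to every aspherical compact K\"ahler manifold whose Albanese map is virtually finite. For $n=2$ we give a second, topological proof using a two-cusped ball quotient of Di Cerbo and Stover.
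\end{abstract}

\section{Introduction}\label{sec:Intro}

Let $\B^n$ be the unit ball in $\C^n$ with its Bergman metric, whose group of holomorphic isometries is $\PU(n,1)$. A ball quotient is a manifold $M=\B^n/\Gam$, where $\Gam\subset\PU(n,1)$ is a torsion-free lattice. Such a group has cohomological dimension $2n$ when $M$ is compact and $2n-1$ otherwise, so it acts freely on no contractible complex of smaller dimension. On the other hand, its $L^2$ Betti numbers $b_j^{(2)}(\Gam)$ are concentrated in the middle degree $j=n$ \cite{Bor85, Gab02}.

Gaboriau \cite{Gab02} introduced an invariant that lies between these two quantities. The \emph{ergodic dimension} $\edim(\Lam)$ of a countable group $\Lam$ is the least dimension of a contractible simplicial complex on which $\Lam$ acts freely, where the complex may be random with $\Lam$-invariant law (see \S\ref{ssec:Erg}). It is an invariant of measure equivalence, and so it takes the same value on all lattices in a given Lie group. The infinite groups of ergodic dimension one are the treeable groups, which include the lattices in $\PU(1,1)$. A product of $k$ nonabelian free groups has ergodic dimension $k$.

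It is a basic problem to compute this invariant for lattices in simple Lie groups. Gaboriau proved that $b_j^{(2)}(\Lam)=0$ for $j>\edim(\Lam)$. Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT} proved that the fundamental group of a compact aspherical manifold of dimension $m\ge2$ has ergodic dimension at most $m-1$. For a lattice in $\PU(n,1)$ these results give
\[
n\le\edim(\Gam)\le 2n-1.
\]
To our knowledge no better bounds were available, and the value was unknown for every $n\ge2$. We show that it is always the lower bound.

\begin{thm}\label{thm:Main1}
For every $n\ge1$, every lattice in $\PU(n,1)$ has ergodic dimension $n$.
\end{thm}

Theorem \ref{thm:Main1} follows from a statement about K\"ahler manifolds. We call a holomorphic map \emph{finite} if it is proper and has finite fibers.

\begin{thm}\label{thm:Main2}
Let $M$ be an aspherical compact K\"ahler manifold of complex dimension $n$. Suppose that some finite \'etale cover of $M$ has finite Albanese map. Then $\edim(\pi_1(M))\le n$, and equality holds if $\chi(M)\neq0$.
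\end{thm}

For example, the surface bundles of Atiyah and Kodaira admit finite maps to products of curves of genus at least two. Their fundamental groups therefore have ergodic dimension two.

Unlike the vanishing of $L^2$ Betti numbers, an upper bound on ergodic dimension passes to subgroups, and more generally along measure embeddings (see \S\ref{ssec:Erg}). This gives the following application.

\begin{thm}\label{thm:Main3}
Let $\Lam$ be a discrete subgroup of $\PU(n,1)$, or any countable group that measure embeds in a lattice in $\PU(n,1)$. Then $\edim(\Lam)\le n$ and
\[
b_j^{(2)}(\Lam)=0\quad\text{for all } j>n.
\]
Moreover, if $m>n$, then no lattice in $\PU(m,1)$ or $\SO(2m,1)$ measure embeds in a lattice in $\PU(n,1)$.
\end{thm}

Here $\Lam$ need not be geometrically finite, or even finitely generated. The action dimension conjecture of Davis and Okun \cite{DO01} predicts that a group acting properly on a contractible $2n$-manifold has no $L^2$ homology above degree $n$. Theorem \ref{thm:Main3} confirms this for all proper holomorphic actions on the ball.

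Our starting point is a construction of Di Cerbo and Stover \cite{DCS}. They build explicit ball quotients whose Albanese map is a fibration over an elliptic curve, and pull back covers of that curve to obtain a tower. They then use a lemma of Nori \cite{Nor83} to show that a single fiber carries the fundamental group of the infinite abelian cover. In other words, the Albanese map controls which cells are needed to build that cover from a small piece. They need to exclude cells of low dimension. We use the same kind of tower to exclude cells of dimension greater than $n$, and we then place the tower at random to make the construction invariant.

Two further ingredients have clear precedents. Our bound on the dimension of the cells is the argument of Andreotti and Frankel \cite{AF59}, in the relative form that Andreotti and Narasimhan \cite{AN62} used for Runge pairs. The combination of nested random cubes with Runge's theorem comes from Weiss's construction of measurable entire functions \cite{Wei97}. For other applications of complex Morse theory to abelian covers of ball quotients, see Llosa Isenrich and Py \cite{LIP24}.

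Section \ref{sec:Prelim} contains background on ergodic dimension, Albanese maps of ball quotients, and attaching cells. We prove Theorem \ref{thm:Main2} in \S\ref{sec:Kahler} and deduce Theorems \ref{thm:Main1} and \ref{thm:Main3} in \S\ref{sec:Lattices}. In \S\ref{sec:Cusped} we return to the surfaces of \cite{DCS} and prove the following result. It gives a proof of the case $n=2$ of Theorem \ref{thm:Main1} that needs neither automorphic forms nor plurisubharmonic functions.

\begin{thm}\label{thm:Main4}
Let $X$ be a smooth projective surface and $\psi:X\to E$ a morphism onto an elliptic curve, with connected fibers and nondegenerate critical points. Let $D\subset X$ be a nonempty smooth curve that is \'etale over $E$. If $X\ssm D$ is aspherical, then $\edim(\pi_1(X\ssm D))\le2$.
\end{thm}

\section{Preliminaries}\label{sec:Prelim}

\subsection{Ergodic dimension, measure embeddings and $L^2$ Betti numbers}\label{ssec:Erg}

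Let a countable group $\Lam$ act on a standard probability space $\Omega$, preserving the measure. A \emph{$\Lam$-complex} over $\Omega$ consists of:
\begin{enumerate}
\item a standard Borel space $V$ and a countable-to-one Borel map $V\to\Omega$;
\item a free Borel action of $\Lam$ on $V$ that lifts the action on $\Omega$ and has a Borel fundamental domain;
\item for each $\omega\in\Omega$, a simplicial complex $\Sigma_\omega$ whose vertex set is the fiber $V_\omega$.
\end{enumerate}
For each $k$, the set of $(k+1)$-tuples in $V$ that span a simplex must be Borel and $\Lam$-invariant. The ergodic dimension $\edim(\Lam)$ is the least $n$ for which there is a $\Lam$-complex, over some $\Omega$, such that almost every $\Sigma_\omega$ is contractible of dimension at most $n$.

In \cite{Gab02} the action on $\Omega$ is required to be free. This makes no difference, since a $\Lam$-complex over $\Omega$ pulls back to the product of $\Omega$ with the Bernoulli shift $[0,1]^\Lam$.

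\begin{thm}[Gaboriau {\cite[\S\S3, 6]{Gab02}}]\label{thm:Gab}
For every countable group $\Lam$, we have $b_j^{(2)}(\Lam)=0$ for all $j>\edim(\Lam)$.
\end{thm}

We say that $\Lam$ \emph{measure embeds} in $\Gam$ if the two groups have commuting free measure-preserving actions on a nonzero standard $\sigma$-finite measure space $S$, with Borel fundamental domains $S_\Lam$ and $S_\Gam$, such that $S_\Gam$ has finite measure. The main example is a locally compact second countable group $S$ with Haar measure, where $\Lam$ is a discrete subgroup acting on the left and $\Gam$ is a lattice acting on the right. In particular, two lattices in the same group measure embed in one another, as do a countable group and any of its finite index subgroups.

The next lemma is the argument behind the invariance of $\edim$ under measure equivalence in \cite{Gab02}.

\begin{lem}\label{lem:Mono}
If $\Lam$ measure embeds in $\Gam$, then $\edim(\Lam)\le\edim(\Gam)$.
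\end{lem}

\begin{proof}
Let $V\to\Omega$ be a $\Gam$-complex with fundamental domain $V_0$. Form the quotients $\Omega'=(S\times\Omega)/\Gam$ and $V'=(S\times V)/\Gam$ by the diagonal actions. The space $\Omega'\cong S_\Gam\times\Omega$ has a finite $\Lam$-invariant measure, which we normalize. The fiber of $V'$ over $[s,\omega]$ is identified with $V_\omega$, and we give it the simplicial structure $\Sigma_\omega$. By $\Gam$-invariance this does not depend on the representative $(s,\omega)$. Finally $V'\cong S\times V_0$, with $\Lam$ acting on the first factor, so $S_\Lam\times V_0$ is a fundamental domain for $\Lam$. Thus $V'$ is a $\Lam$-complex with the same fibers as $V$.
\end{proof}

\subsection{Ball quotients and their Albanese maps}

For every $n$, there is a torsion-free cocompact arithmetic lattice $\Gam_0\subset\PU(n,1)$ with $b_1(\Gam_0)>0$; see \cite{Kaz77} and \cite[Ch.\ VIII]{BW}. Since $\Gam_0$ is arithmetic, its commensurator is dense in $\PU(n,1)$ \cite{Bor66}. The following consequence is known (see \cite{LIP24}), and we recall the proof.

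\begin{lem}\label{lem:Alb}
There is a finite index subgroup $\Gam\subset\Gam_0$ such that the Albanese map of $\B^n/\Gam$ is an immersion. In particular, this map is finite.
\end{lem}

\begin{proof}
By Hodge theory there is a nonzero $\Gam_0$-invariant holomorphic $1$-form $\theta$ on $\B^n$. Consider the forms $g^*\theta$ for $g$ in the commensurator. If they all vanish on a nonzero tangent vector $v$, then by density $\theta(g_*v)=0$ for all $g\in\PU(n,1)$. This is impossible, because $\PU(n,1)$ is transitive on complex tangent lines. Hence these forms span every cotangent space.

Finitely many of them span at all points of a compact set meeting every $\Gam_0$-orbit. Each of these has a finite $\Gam_0$-orbit. The union of their orbits is a finite set of forms that spans at every point of $\B^n$. Take $\Gam$ to be the subgroup of $\Gam_0$ fixing each of them.
\end{proof}

\subsection{Attaching cells}

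We say that a pair of spaces $(Y,Y_0)$ has \emph{cell dimension at most $n$} if the inclusion of $Y_0$ extends to a homotopy equivalence $Y'\to Y$, where $Y'$ is obtained from $Y_0$ by successively attaching finitely many cells of dimension at most $n$. We allow $Y_0$ to be empty.

We use the following standard fact \cite[Lemmas 3.6, 3.7]{Mil63}. If $f:Z\to Y_0$ is a homotopy equivalence and $\sigma:S^{k-1}\to Z$ is a map such that $f\circ\sigma$ is homotopic to $\sigma_0$, then $f$ extends to a homotopy equivalence
\begin{equation}\label{eq:Attach}
Z\cup_\sigma e^k\longrightarrow Y_0\cup_{\sigma_0}e^k.
\end{equation}
It follows that if $(Y,Y_1)$ and $(Y_1,Y_0)$ have cell dimension at most $n$, then so does $(Y,Y_0)$.

\begin{lem}\label{lem:Simp}
Suppose that $(Y,Y_0)$ has cell dimension at most $n$. Let $f_0:K_0\to Y_0$ be a homotopy equivalence from a finite simplicial complex of dimension at most $n$. Then $K_0$ is a subcomplex of a finite simplicial complex $K$ of dimension at most $n$ such that $f_0$ extends to a homotopy equivalence $K\to Y$.
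\end{lem}

\begin{proof}
It suffices to treat one cell $e^k$, and the case $k=0$ is clear. By simplicial approximation, the map $\sigma:S^{k-1}\to K_0$ in \eqref{eq:Attach} can be taken to be simplicial for some triangulation of the sphere. Let $K$ be its simplicial mapping cone, as in the proof of \cite[Thm.\ 2C.5]{Hat02}. It is obtained from $K_0$, without subdividing $K_0$, by adding simplices of dimension at most $k$. It is homotopy equivalent to $K_0\cup_\sigma e^k$ relative to $K_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:Main2}}\label{sec:Kahler}

\subsection{Nested cubes and random towers}\label{ssec:Cubes}

Fix $d\ge1$. Set $N_0=1$, and for $j\ge1$ set $k_j=2^{j+2}$ and $N_j=k_jN_{j-1}$. Let $Q_j=[0,N_j]^d$ for $j\ge0$, and for $j\ge1$ define
\[
Q_j'=[N_{j-1},N_j-N_{j-1}]^d,\qquad I_j=N_{j-1}\cdot\{1,\dots,k_j-2\}^d.
\]
Thus $Q_j$ is tiled by $k_j^d$ translates of $Q_{j-1}$, and the translates $c+Q_{j-1}$ with $c\in I_j$ tile $Q_j'$.

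We replace the cubes by smooth convex bodies. For $j\ge1$, choose $r_j$ strictly between $N_j/2-N_{j-1}$ and $N_j/2$. Then choose an integer $m_j$ so large that the sum in
\[
g_j(x)=\sum_{i=1}^d\Big(\frac{x_i-N_j/2}{r_j}\Big)^{2m_j}-t_j
\]
is less than $1/2$ on $Q_j'$. The constant $t_j\in(1/2,1)$ will be chosen generically in each application. The function $g_j$ is convex and negative on $Q_j'$, and the body $C_j=\{g_j\le0\}$ lies in the interior of $Q_j$. We put $g_0=1$ and $C_0=\emptyset$. The bodies $c+C_{j-1}$ with $c\in I_j$ are pairwise disjoint and lie in the interior of $Q_j'$.

Now let $M$ be a connected aspherical manifold, possibly with boundary, with fundamental group $\Gam$ and universal cover $\wt M$. Let $\tau:\Gam\to\Z^d$ be a surjection and $\wh M=\wt M/\ker\tau$. We write the action of $\Z^d$ on $\wh M$ additively. Given a continuous $\Z^d$-equivariant map $a:\wh M\to\R^d$, define
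\begin{equation}\label{eq:Blocks}
W_j=a^{-1}(C_j),\qquad U_j=\bigsqcup_{c\in I_j}(c+W_{j-1})\subset W_j.
\end{equation}

\begin{prop}\label{prop:Crit}
If $(W_j,U_j)$ has cell dimension at most $n$ for every $j\ge1$, then $\edim(\Gam)\le n$.
\end{prop}

\begin{proof}
Start with $K_0=\emptyset$ and apply Lemma \ref{lem:Simp} inductively. We obtain finite simplicial complexes $K_j$ of dimension at most $n$ and homotopy equivalences $f_j:K_j\to W_j$ with the following property. The complex $K_j$ contains $I_j\times K_{j-1}$ as a subcomplex, and
\begin{equation}\label{eq:Compat}
f_j(c,y)=c+f_{j-1}(y)\qquad(c\in I_j,\ y\in K_{j-1}).
\end{equation}

\medskip\noindent\emph{The probability space.}
Let $\Omega=\varprojlim\Z^d/N_j\Z^d$ with its Haar probability measure, on which $\Gam$ acts by translations through $\tau$. A point $\omega\in\Omega$ is a decreasing sequence of cosets $\omega_j$ of $N_j\Z^d$. For each $j$, the cubes $c+Q_j$ with $c\in\omega_j$ tile $\R^d$, and each tiling refines the next.

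For $j\ge1$ and $c\in\omega_j$, the \emph{parent} of $(j,c)$ is the unique pair $(j+1,c^+)$ with $c^+\in\omega_{j+1}$ and $c+Q_j\subset c^++Q_{j+1}$. Call $(j,c)$ \emph{inner} if $c-c^+\in I_{j+1}$. Say that $(j,c)$ \emph{survives} if it and all of its ancestors are inner. The parent of a surviving pair survives, and so do its inner children.

Let $\Omega_0$ be the set of $\omega$ such that every compact subset of $\R^d$ lies in $c+C_j$ for some surviving pair $(j,c)$. This set is Borel and $\Z^d$-invariant, and we claim that it has full measure. Let $c_j\in\omega_j$ be the point with $0\in c_j+[0,N_j)^d$. Then $(j,c_j)$ is the parent of $(j-1,c_{j-1})$, and $c_{j-1}-c_j$ is uniformly distributed on $N_{j-1}\cdot\{0,\dots,k_j-1\}^d$. Hence
\begin{equation}\label{eq:Deep}
c_{j-1}-c_j\in N_{j-1}\cdot\{2,\dots,k_j-3\}^d
\end{equation}
fails with probability at most $4d/k_j$. By the Borel--Cantelli lemma, almost surely \eqref{eq:Deep} holds for all large $j$. In that case, for all large $j$ the pair $(j,c_j)$ survives and
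\[
[-N_{j-1},N_{j-1}]^d\subset c_j+Q_j'\subset c_j+C_j.
\]
This proves the claim.

\medskip\noindent\emph{The complexes.}
Fix $\omega\in\Omega_0$. Any two surviving pairs have a common ancestor, since their bodies lie in a surviving body of larger level. Take one copy $K_{j,c}$ of $K_j$ for each surviving pair. Include it in $K_{j+1,c^+}$ as the subcomplex $\{c-c^+\}\times K_j$, and let $K(\omega)$ be the union of this directed system. It is a simplicial complex of dimension at most $n$. By \eqref{eq:Compat}, the maps $c+f_j$ fit together to give a map
\[
f_\omega:K(\omega)\longrightarrow\wh M.
\]

Each restriction $K_{j,c}\to c+W_j$ is a homotopy equivalence. Every compact subset of $K(\omega)$ lies in some $K_{j,c}$, and every compact subset of $\wh M$ lies in some $c+W_j$ with $(j,c)$ surviving. Taking direct limits of homotopy groups shows that $f_\omega$ is a weak homotopy equivalence.

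Let $\Sigma_\omega$ be the pullback of the covering $\wt M\to\wh M$ by $f_\omega$. It is the universal cover of the aspherical complex $K(\omega)$, so it is a contractible simplicial complex of dimension at most $n$. Translation by $\lambda\in\Z^d$ gives an isomorphism $K(\omega)\to K(\omega+\lambda)$ that is compatible with the maps to $\wh M$. Combining this with the deck action on $\wt M$, each $\gamma\in\Gam$ gives an isomorphism $\Sigma_\omega\to\Sigma_{\omega+\tau(\gamma)}$. These isomorphisms respect the group law.

\medskip\noindent\emph{Measurability.}
Call a vertex $v$ of $K_j$ \emph{new} if it does not lie in $I_j\times K_{j-1}$. For each new vertex, choose a lift $\wt v\in\wt M$ of $f_j(v)$. Every vertex of $K(\omega)$ is a new vertex of $K_{j,c}$ for exactly one surviving pair $(j,c)$. The vertices of $\Sigma_\omega$ above it correspond to the points $\gamma\wt v$ with $\tau(\gamma)=c$. The total vertex set is therefore
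\[
V=\{(\omega,j,v,\gamma)\ :\ v\text{ is new in }K_j,\ (j,\tau(\gamma))\text{ survives for }\omega\}.
\]
This is a Borel subset of the product of $\Omega_0$ with a countable set. The group $\Gam$ acts by translation on $\omega$ and by left multiplication on $\gamma$, so the condition $\gamma=1$ defines a Borel fundamental domain.

The part of $\Sigma_\omega$ lying over $K_{j,c}$, together with the labels $(j',v,\gamma)$ of its vertices, depends only on $(j,c)$. Thus a given finite set of labels spans a simplex exactly when some pair $(j,c)$ from a fixed countable list survives. This is a Borel condition on $\omega$. Hence $V$ is a $\Gam$-complex over $\Omega_0$, and the proposition follows.
\end{proof}

\subsection{Finite Albanese maps}

Let $M$ be a compact K\"ahler manifold of dimension $n$ with finite Albanese map $M\to\C^q/L$. The induced map $\tau:\pi_1(M)\to L$ is onto, and the Albanese map lifts to a finite holomorphic $L$-equivariant map
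\[
a:\wh M\longrightarrow\C^q.
\]
A complex space with a finite map to a Stein space is Stein \cite[Ch.\ V, \S1]{GR79}. Hence $\wh M$ carries a smooth strictly plurisubharmonic function $s$.

Put $d=2q$ and choose real linear coordinates $x_1,\dots,x_d$ on $\C^q$ that identify $L$ with $\Z^d$. Each $x_i$ is the real part of a complex linear form $\ell_i$. By Sard's theorem we can choose the constants $t_j$ so that $0$ is a regular value of every $g_j\circ a$. The sets $W_j$ and $U_j$ of \eqref{eq:Blocks} are then compact manifolds with boundary.

\begin{lem}\label{lem:Stein}
For every $j\ge1$, the pair $(W_j,U_j)$ has cell dimension at most $n$.
\end{lem}

\begin{proof}
Write $N=N_{j-1}$ and $P=\bigcup_{c\in I_j}(c+C_{j-1})$, so that $U_j=a^{-1}(P)$. We construct a plurisubharmonic function having both $P$ and $C_j$ as sublevel sets.

Fix a regularized maximum $\mu:\R^2\to\R$. This is a smooth convex function, nondecreasing in each variable, such that
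\[
\max(y,z)\le\mu(y,z)\le\max(y,z)+1,
\]
with $\mu(y,z)=\max(y,z)$ when $|y-z|\ge1$. Applied to two smooth plurisubharmonic functions, it yields a smooth plurisubharmonic function.

\medskip\noindent\emph{Step 1: separating $P$ from the walls.}
Let $Z\subset Q_j$ be the union of the boundaries of the $k_j^d$ translates of $Q_{j-1}$ that tile $Q_j$. Choose a finite union $J\subset\R\ssm N\Z$ of disjoint compact intervals that contains every coordinate of every point of $P$. Choose $R$ with $|\operatorname{Im}\ell_i|\le R$ on $Q_j$ for all $i$. Consider the compact subsets
\[
F_0=J+\sqrt{-1}\,[-R,R],\qquad F_1=\{0,N,\dots,k_jN\}+\sqrt{-1}\,[-R,R]
\]
of $\C$. They are disjoint, and their union has connected complement. By Runge's theorem there is a polynomial $p$ with $|p|^2<1/d$ on $F_0$ and $|p|>1$ on $F_1$. The plurisubharmonic function
\[
\varphi=\sum_{i=1}^d|p\circ\ell_i|^2-1
\]
is then negative on $P$ and positive on $Z$.

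\medskip\noindent\emph{Step 2: the lower level set.}
On each tile $c+Q_{j-1}$ of $Q_j$, define $h_c(x)=g_{j-1}(x-c)$ if $c\in I_j$, and $h_c=1$ otherwise. These functions are convex, hence plurisubharmonic. Choose $A>0$ so large that $A\varphi>h_c+1$ on the boundary of every tile, and $A\varphi<h_c-1$ on $c+C_{j-1}$ for every $c\in I_j$. On each tile set
\[
\Phi=\mu(h_c,A\varphi).
\]
Near $Z$ this equals $A\varphi$, so $\Phi$ is a smooth plurisubharmonic function on the interior of $Q_j$. Near $c+C_{j-1}$, for $c\in I_j$, it equals $h_c$. Outside $P$ we have $\Phi\ge h_c>0$.

\medskip\noindent\emph{Step 3: the upper level set.}
Choose $\delta>0$ with $g_j\le-2\delta$ on $Q_j'$. Put $h=A'(g_j+\delta)$ and $b=A'\delta$, where $A'$ is so large that $h<\Phi-1$ on $Q_j'$ and $b>\max_{C_j}\Phi+2$. Set
\[
\Psi=\mu(\Phi,h).
\]
Then $\Psi=\Phi$ on $Q_j'$ and $\Psi=h$ near $\partial C_j$, where $h$ takes the value $b$. At an interior point of $C_j$, either $\Psi=h<b$ or $\Psi\le\Phi+2<b$. Outside $P$ we have $\Psi\ge\Phi>0$.

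\medskip\noindent\emph{Step 4: Morse theory.}
Let $W$ be the compact cobordism obtained from $W_j$ by removing the interior of $U_j$, and let $u=\Psi\circ a$ on $W$. This function is plurisubharmonic. It equals $0$ on $\partial U_j$, equals $b$ on $\partial W_j$, and lies strictly between these values elsewhere. By the choice of $t_{j-1}$ and $t_j$, it has no critical points on $\partial W$.

Let $\eta$ be a cutoff function, compactly supported in the interior of $W$, that equals $1$ on a neighborhood of the critical set of $u$. For small $\epsilon>0$, all critical points of $u+\epsilon\eta s$ lie in that neighborhood, where this function is strictly plurisubharmonic. A further $C^2$-small perturbation in the interior gives a Morse function on the cobordism $W$ that is strictly plurisubharmonic near each of its critical points.

At such a point the Hessian has positive trace on every complex line, so a subspace on which it is negative definite contains no complex line. The index is therefore at most $n$. By Morse theory \cite[\S3]{Mil63}, the pair $(W_j,U_j)$ has cell dimension at most $n$.
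\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main2}]
By Lemma \ref{lem:Mono} we may pass to a finite cover, so we assume that the Albanese map of $M$ is finite. Lemma \ref{lem:Stein} and Proposition \ref{prop:Crit} give $\edim(\pi_1(M))\le n$.

By Theorem \ref{thm:Gab}, the $L^2$ Betti numbers of $M$ vanish above degree $n$. By Poincar\'e duality they also vanish below degree $n$, and hence
\[
b_n^{(2)}(\pi_1(M))=(-1)^n\chi(M);
\]
see \cite[Thm.\ 1.35]{Luc02}. If $\chi(M)\ne0$, a second application of Theorem \ref{thm:Gab} gives $\edim(\pi_1(M))\ge n$.
\end{proof}

\section{Proof of Theorems \ref{thm:Main1} and \ref{thm:Main3}}\label{sec:Lattices}

\begin{proof}[Proof of Theorem \ref{thm:Main1}]
Let $\Gam$ be the lattice from Lemma \ref{lem:Alb}. The manifold $\B^n/\Gam$ is compact, K\"ahler and aspherical, and its Albanese map is finite. By the Gauss--Bonnet formula its Euler characteristic is a nonzero multiple of its volume. Theorem \ref{thm:Main2} gives $\edim(\Gam)=n$. Any other lattice in $\PU(n,1)$ measure embeds in $\Gam$, and conversely, so it has the same ergodic dimension by Lemma \ref{lem:Mono}.
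\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main3}]
A discrete subgroup of $\PU(n,1)$ measure embeds in any lattice of that group. The first assertion therefore follows from Theorem \ref{thm:Main1}, Lemma \ref{lem:Mono} and Theorem \ref{thm:Gab}.

A torsion-free cocompact lattice in $\PU(m,1)$ or $\SO(2m,1)$ has $b_m^{(2)}\neq0$ \cite{Bor85}. Hence every lattice in these groups has ergodic dimension at least $m$. The second assertion now follows from the first.
\end{proof}

\begin{rem}
For the lattice $\Gam$ of Lemma \ref{lem:Alb}, the minimum in the definition of $\edim(\Gam)$ is attained by a familiar free action. The profinite completion of $\Gam$ maps equivariantly onto the space $\Omega$ of \S\ref{ssec:Cubes}, so our complex pulls back to it.
\end{rem}

\begin{rem}
We do not prove that \emph{every} free probability measure preserving action of a lattice in $\PU(n,1)$ carries a contractible complex of dimension $n$. Our argument says nothing about Bernoulli shifts, for instance. It also does not determine the ergodic dimension of lattices in $\SO(m,1)$ for $m\ge4$.
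\end{rem}

\section{Cusped surfaces over elliptic curves}\label{sec:Cusped}

In this section the Albanese map is replaced by a fibration with punctured fibers, and the hypothesis of Proposition \ref{prop:Crit} can be checked directly.

\begin{proof}[Proof of Theorem \ref{thm:Main4}]
Since $D$ is \'etale over $E$, it is transverse to the fibers and misses the critical points of $\psi$. Remove a small open tubular neighborhood of $D$ that is adapted to the fibers. We obtain a compact manifold with boundary $M$, homotopy equivalent to $X\ssm D$, and a Lefschetz fibration $M\to E$. Its regular fiber $F$ is a connected surface with nonempty boundary, so $F$ has the homotopy type of a finite graph.

Identify $E$ with $\R^2/\Z^2$. As the fibers are connected, $\tau=\psi_*:\pi_1(M)\to\Z^2$ is onto. The fibration lifts to an equivariant Lefschetz fibration $a:\wh M\to\R^2$ with a discrete set of critical values. Choose the constants $t_j$ so that the boundaries of the discs $C_j$ avoid this set. We check that $(W_j,U_j)$ has cell dimension at most $2$.

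If $j\ge2$, join the discs $c+C_{j-1}$, for $c\in I_j$, by disjoint bands in the pattern of a tree. We choose the bands inside the interior of $C_j$ and away from the critical values. The result is a single disc $\Delta$. The fibration is trivial over each band, so up to homotopy the band attaches a copy of $F\times[0,1]$ along $F\times\{0,1\}$. Since $F$ is homotopy equivalent to a graph, the pair $(a^{-1}(\Delta),U_j)$ has cell dimension at most $2$. If $j=1$, then $U_1$ is empty. We let $\Delta$ be a small disc of regular values in the interior of $C_1$, and the same conclusion holds.

The region between $\Delta$ and $\partial C_j$ is an annulus. Thus $W_j$ is obtained from $a^{-1}(\Delta)$ by attaching one $2$-handle for each critical point over this annulus \cite[\S8.2]{GS99}. It follows that $(W_j,U_j)$ has cell dimension at most $2$, and Proposition \ref{prop:Crit} completes the proof.
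\end{proof}

We now recall the smallest of the two-cusped examples in \cite[\S5]{DCS}. Let $\rho=e^{2\pi i/3}$ and $G=\C/\Z[\rho]$. Let $B$ be the bielliptic surface obtained as the quotient of $G\times G$ by
\[
(w,z)\longmapsto\Big(\rho w,\ z+\frac{1-\rho}{3}\Big).
\]
The image of the diagonal $\{w=z\}$ has one triple point, and the image of $\{w=2/3\}$ is a smooth elliptic curve through that point. Let $X$ be the blowup of $B$ there. The proper transforms of the two curves are disjoint elliptic curves $T_0$ and $T_1$, with $T_0^2=-3$ and $T_1^2=-1$. With $D=T_0+T_1$ we have
\[
(K_X+D)^2=3=3\chi(X\ssm D).
\]
Di Cerbo and Stover conclude from the equality case of the logarithmic Bogomolov--Miyaoka--Yau inequality that $X\ssm D$ is a ball quotient.

The coordinate $z$ induces the Albanese map $\psi:X\to E$, which has connected fibers. Its only critical point is the node where the exceptional curve meets the proper transform of a smooth fiber of $B\to E$. The curves $T_0$ and $T_1$ are elliptic and map onto $E$, so they are \'etale over $E$. By Theorem \ref{thm:Main4}, the lattice $\pi_1(X\ssm D)$ has ergodic dimension at most $2$. By Lemma \ref{lem:Mono}, the same bound holds for every lattice in $\PU(2,1)$. Since $b_2^{(2)}\ne0$ for cocompact lattices, we recover Theorem \ref{thm:Main1} for $n=2$. \qed

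\end{document}
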